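\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{geometry}
\usepackage{hyperref}

\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}
\newtheorem{lem}{Lemma}[section]
\newtheorem{prop}[lem]{Proposition}
\newtheorem{rmk}[lem]{Remark}

\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\D}{\mathcal D}
\newcommand{\F}{\mathcal F}
\newcommand{\cH}{\mathcal H}
\newcommand{\cL}{\mathcal L}
\newcommand{\ee}{\mathfrak e}
\newcommand{\eps}{\varepsilon}
\newcommand{\Mod}{\mathrm{Mod}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newcommand{\ba}{\mathbf a}
\newcommand{\bb}{\mathbf b}

\title[Exponentially long stability of Hartree two-solitons]{Exponentially long stability of elliptic two-soliton solutions of the Hartree equation}
\author{Claude}
\date{Autonomous unpublished manuscript}

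\begin{document}

\begin{abstract}
We prove that two solitons of the three-dimensional gravitational Hartree equation on an elliptic orbit of size $r$ can stay bound for a time $e^{cr}$, with almost constant masses, orbital energy and angular momentum. The previously known time was of order $r^2$. Our solutions follow the Kepler orbit itself for a time of order exactly $r^{11/2}$ when it is eccentric, and for an exponentially long time when it is circular.
\end{abstract}

\maketitle

\section{Introduction}

This paper concerns the gravitational Hartree equation on $\R\times\R^3$,
\begin{equation}\label{hartree}
iu_t=\F(u):=-\Delta u+\phi_{|u|^2}u,\qquad \phi_\rho=-\frac1{4\pi|x|}*\rho .
\end{equation}
Solutions with $H^1$ data are global. They conserve the mass $\|u\|_{L^2}^2$ and the energy
\[
\cH(u)=\frac12\int|\nabla u|^2+\frac14\int\phi_{|u|^2}|u|^2,
\]
and these two quantities control the $H^1$ norm \cite{Caz}.

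Let $Q$ be the positive radial solution of $\F(Q)+Q=0$ \cite{Lieb}. It is smooth and decays exponentially with all its derivatives, and $e^{it}Q$ is orbitally stable \cite{CL}. We label its rescalings by their mass $m$:
\[
Q_m=\lambda^{-2}Q(\cdot/\lambda),\qquad \omega_m=\lambda^{-2},\qquad \lambda=\|Q\|_{L^2}^2/m .
\]
For $q=(\alpha_j,\beta_j,m_j,\theta_j)_{j=1,2}\in\R^{16}$, the associated \emph{two-soliton} is
\[
\Sigma(q)=g_1Q_{m_1}+g_2Q_{m_2},\qquad g_jf(x)=e^{i\theta_j+i\beta_j\cdot(x-\alpha_j)}f(x-\alpha_j).
\]
Put $j'=3-j$, $\alpha=\alpha_2-\alpha_1$ and $\beta=\beta_2-\beta_1$. To leading order, distant solitons obey
\begin{equation}\label{kepler}
\dot\alpha_j=2\beta_j,\quad \dot\beta_j=-\frac{m_{j'}}{4\pi}\frac{\alpha_j-\alpha_{j'}}{|\alpha|^3},\quad \dot m_j=0,\quad
\dot\theta_j=\omega_{m_j}+|\beta_j|^2+\frac{m_{j'}}{4\pi|\alpha|}.
\end{equation}
This is the Kepler problem together with the phase law of \cite{Wu2}, where the phase is written $\gamma_j=\theta_j-\beta_j\cdot\alpha_j$. It conserves
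\[
E=|\beta|^2-\frac{\mu}{|\alpha|}\quad\text{and}\quad \ell=\alpha\times\beta,\qquad\text{where }\ \mu=\frac{m_1+m_2}{4\pi}.
\]
A solution $q^0(t)$ of \eqref{kepler} is \emph{elliptic} if $E^0<0$ and $\ell^0\neq0$. We always take its center of mass to be at rest at the origin.

Krieger, Martel and Rapha\"el \cite{KMR} constructed solutions of \eqref{hartree} asymptotic to hyperbolic and parabolic orbits, and Wu \cite{Wu1} treated any number of solitons. In these regimes the interaction decays in time. For ellipses it does not, and the only result we know is due to Wu \cite{Wu2}. Suppose that $r\le|\alpha^0(t)|\le C_er$ with $r$ large. Wu finds a profile within $O(r^{-3})$ of $\Sigma(q^0(0))$ such that solutions starting close enough to it stay $\delta$-close to $\Sigma(q^0(t))$ for $t\le\nu r^2$. This is about $r^{1/2}$ revolutions. The limit $r^2$ arises because a Gr\"onwall factor $e^{Ct/r}$ multiplies an error $e^{-cr}$. For a single NLS soliton in a weak external potential, Bambusi and Maspero \cite{BM} control the orbital energy on every polynomial time scale.

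\medskip\noindent\textbf{The main results:}

We remove the Gr\"onwall factor altogether. Below, $u$ is the solution of \eqref{hartree} with $u(0)=u_0\in H^1$.

\begin{thm}\label{thm1}
Given $m_1^0,m_2^0>0$ and $C_e\ge1$, there are $c,C,\bar r>0$ with the following property. Let $r>\bar r$, and let $q^0$ be an elliptic solution of \eqref{kepler} with masses $m_j^0$, $\min_t|\alpha^0(t)|\ge r$ and $|\alpha^0(0)|\le C_er$. Then there is $R_0\in H^1$ with
\begin{equation}\label{R0}
\|R_0-\Sigma(q^0(0))\|_{H^1}\le Cr^{-3}
\end{equation}
such that, whenever
\[
\|u_0-R_0\|_{H^1}\le\kappa,\qquad e^{-cr}\le\kappa\le cr^{-1/2},
\]
there is a $C^1$ path $q(t)$ which satisfies, for $0\le t\le c/\kappa$,
\begin{gather}
\|u(t)-\Sigma(q(t))\|_{H^1}\le C(r^{-3}+\kappa^{1/2}),\notag\\
|\alpha(t)|>r/2,\qquad |m_j(t)-m_j^0|\le C\kappa,\label{orb1}\\
|E(t)-E^0|\le C(r^{-6}+\kappa r^{-1/2}),\qquad
|\ell(t)-\ell^0|\le C\big(r^{-6}+\kappa\max_{[0,t]}|\alpha|\big).\label{orb2}
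\end{gather}
In particular, for $\kappa=e^{-cr}$ these bounds hold up to the time $ce^{cr}$.
\end{thm}

Theorem \ref{thm1} needs no bound on the eccentricity. If $|\alpha^0(t)|\le C_er$ for all $t$, it shows that $|\alpha(t)|\sim r$ and that $E$ and $\ell$ have relative variation $O(r^{-5}+\kappa r^{1/2})$. The next theorem determines how long the parameters can be taken equal to $q^0(t)$, as they are in \cite{Wu2}.

\begin{thm}\label{thm2}
In Theorem \ref{thm1}, assume also that $|\alpha^0(t)|\le C_er$ for all $t$. Let $d(t)=\|u(t)-\Sigma(q^0(t))\|_{H^1}$.
\begin{enumerate}
\item If $\|u_0-R_0\|_{H^1}\le\kappa$ and $r^{-11/2}\le\kappa\le r^{-2}$, then
\[
d(t)\le C(r^{-1/2}+\kappa t),\qquad 0\le t\le c/\kappa .
\]
\item For each $e_0>0$ there are $\delta_0,C'>0$ such that the following holds for large $r$. If the orbit has eccentricity at least $e_0$ and $\|u_0-R_0\|_{H^1}\le r^{-6}$, then $d(t)\ge\delta_0$ for some $t\le C'r^{11/2}$.
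\item If the orbit is circular, there is another profile $R_0'$ satisfying \eqref{R0} such that $\|u_0-R_0'\|_{H^1}\le e^{-cr}$ implies $d(t)\le Cr^{-3}$ for $0\le t\le e^{cr/4}$.
\end{enumerate}
\end{thm}

\begin{rmk}
With $\kappa=r^{-11/2}$, part (1) is the theorem of \cite{Wu2} with $\nu r^{11/2}$ in place of $\nu r^2$, on a neighborhood of polynomial size. With $\kappa=Cr^{-3}$, it applies to the uncorrected datum $\Sigma(q^0(0))$ and gives the time $\nu r^3$.
\end{rmk}

\begin{rmk}
Part (2) is caused by tides. Each soliton deforms the other, which creates an attraction of order $r^{-7}$ and makes the ellipse precess, as for binary stars \cite{Sterne}. We find that this attraction is nonzero for all masses. This differs from a remark in \cite[Section 4]{Wu2}, stated without proof and not used there, according to which it vanishes for equal masses.
\end{rmk}

\begin{rmk}
We do not decide whether a pair can stay bound forever, or whether the time $e^{cr}$ is optimal. Also, we prove part (2) for all data $r^{-6}$-close to one of our corrected profiles whose parameters are within $1/r$ of $q^0(0)$, but not for every datum satisfying \eqref{R0}.
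\end{rmk}

The proof replaces the localized energy of \cite{KMR,Wu1,Wu2} by an adiabatic invariant of the form
\[
\|\eps\|_{L^2}^2+(\text{a quadratic form exponentially localized at the two solitons}),
\]
where $\eps$ is the remainder. Between the solitons this is the plain $L^2$ norm, so mass crossing that region produces no error. The localized form comes from an operator Riccati equation, which we solve up to an error $e^{-cr}$. No information on internal modes or dispersion is needed.

Section \ref{sec2} treats the Riccati equation at the ground state. Section \ref{sec3} constructs the approximate solutions and the invariant. Section \ref{sec4} studies the motion of the parameters, and Section \ref{sec5} proves the theorems.

Several ideas are borrowed. Corrected two-soliton profiles go back to \cite{KMR}. The cutoff at scale $r$, the accuracy $e^{-cr}$ and the absence of corrections to the force below order $r^{-7}$ are due to \cite{Wu2}; we rederive these by another method. The iteration in the appendix is the classical one for exponentially accurate slow manifolds \cite{Nei,Mac,KW}, and stabilizing such a manifold by an adiabatic invariant is a known strategy in finite dimensions \cite{Mac,BH}. The Riccati equation is that of the pair excitation kernel of a Bose gas \cite{GMM,GMS}.

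\section{Linearized operators and a Riccati equation}\label{sec2}

We regard complex-valued functions as $\R^2$-valued, with $\ip fg=\Re\int f\bar g$, so that $i$ is a skew-symmetric matrix. Holomorphy always refers to the complexifications of these real spaces, with multilinear expressions extended multilinearly. We write $H^n_\sigma=e^{-\sigma\langle y\rangle}H^n$ and $L^2_\sigma=H^0_\sigma$. Implicit constants depend only on $m_j^0$ and $C_e$. Hardy's inequality gives
\begin{equation}\label{hardy}
\|\phi_{fg}\|_{L^\infty}\lesssim\|f\|_{H^1}\|g\|_{L^2},\qquad
\|\phi_\rho f\|_{L^2}\lesssim\|\rho\|_{L^1}\|f\|_{H^1}.
\end{equation}

The linearization of $\F+\omega_m$ at $Q_m$ is $\cL_mw=L_+\Re w+iL_-\Im w$, where
\[
L_-=-\Delta+\omega_m+\phi_{Q_m^2},\qquad L_+f=L_-f+2\phi_{Q_mf}Q_m .
\]
With $\Lambda=2+y\cdot\nabla$ one has $\partial_mQ_m=\Lambda Q_m/m$ and
\begin{equation}\label{ids}
L_+\Lambda Q_m=-2\omega_mQ_m,\qquad L_-(yQ_m)=-2\nabla Q_m,\qquad \ip{Q_m}{\Lambda Q_m}=m/2 .
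\end{equation}
We use the following known facts, from \cite{Len} and \cite[Lemma 4.4]{Wu1}.

\begin{lem}\label{known}
The kernel of $\cL_m$ is spanned by $iQ_m$ and the components of $\nabla Q_m$. For real $f\in H^1$, we have $\ip{L_+f}f\gtrsim\|f\|_{H^1}^2$ if $f\perp Q_m,yQ_m$, and $\ip{L_-f}f\gtrsim\|f\|_{H^1}^2$ if $f\perp\Lambda Q_m$.
\end{lem}

Write $Q_j=Q_{m_j^0}$ and $\psi_j=(iQ_j,\nabla Q_j,i\nabla Q_j)$. Define a bounded polynomial map $\mathcal G_j:H^4_\sigma\times\R\times\R^7\to H^2_\sigma\times\R^8$ by
\[
\mathcal G_j(v,\omega,\xi)=\Big(\F(v)+\omega v+\xi\cdot\psi_j,\ \int|v|^2,\ \int y|v|^2,\ \ip{iv}{\nabla v},\ \ip v{iQ_j}\Big).
\]
Then $\mathcal G_j(Q_m,\omega_m,0)=(0,m,0,0,0)$.

\begin{lem}\label{border}
For small $\sigma>0$, the differential of $\mathcal G_j$ at $(Q_j,\omega_{m_j^0},0)$ is an isomorphism.
\end{lem}

\begin{proof}
On the unweighted spaces this linear map is Fredholm of index zero. Let $(w,\omega,\xi)$ be in its kernel, so that $w\perp Q_j,yQ_j,i\nabla Q_j,iQ_j$. Pair the first component with $iQ_j$, $\nabla Q_j$, $iyQ_j$ and $\Lambda Q_j$. By \eqref{ids} we get $\xi=0$ and $\omega=0$, and then $w=0$ by Lemma \ref{known}. The conjugate of the map by $e^{\sigma\langle y\rangle}$ converges to it in norm as $\sigma\to0$, so it is invertible for small $\sigma$.
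\end{proof}

We now work on $L^2(\R^3;\C^2)$, with one component for each soliton. Let $\tau_a^0$, $1\le a\le16$, be the vectors whose $j$-th component is one of $-\partial_lQ_j$, $iy_lQ_j$, $\Lambda Q_j/m_j^0$, $iQ_j$ and whose other component is zero. The matrix $\ip{i\tau_a^0}{\tau_b^0}$ is invertible. By Lemma \ref{known}, we can fix $K,c_1>0$ such that
\[
\cL^0:=\cL_{m_1^0}\oplus\cL_{m_2^0}+K\sum_a\ip{\cdot}{i\tau_a^0}\,i\tau_a^0\ \ge\ c_1 .
\]

Let $\mathfrak S^n_\sigma$ be the space of symmetric real-linear integral operators whose kernel, multiplied by $e^{\sigma\langle y\rangle+\sigma\langle y'\rangle}$, lies in $H^n(\R^6)$. Let $\mathfrak A^n_\sigma$ consist of those that anticommute with $i$. We consider operators
\begin{equation}\label{class}
\cL=-\Delta+\operatorname{diag}(\mathsf V_1,\mathsf V_2)+\mathsf K,\qquad \mathsf V_j\in L^\infty(\R^3;\R),\quad \mathsf K\in\mathfrak S^0_\sigma .
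\end{equation}
By Hardy's inequality, $\cL^0$ has this form for small $\sigma$. Split $\cL=A+B$, where $A$ commutes and $B$ anticommutes with $i$. For $k\in\mathfrak A^2_\sigma$ put
\[
\mathcal R(\cL,k)=B+kBk-Ak-kA\in\mathfrak A^0_\sigma .
\]
This is the part of $(1-k)\cL(1-k)$ that anticommutes with $i$. It is a bounded polynomial in $(\mathsf V_1,\mathsf V_2,\mathsf K,k)$. We write $\|k\|$ for the operator norm on $L^2$.

\begin{lem}\label{ric0}
There is $k_0$ with $\|k_0\|<1$ and $\mathcal R(\cL^0,k_0)=0$ such that, for all small $\sigma>0$, $k_0\in\mathfrak A^2_\sigma$ and $\partial_k\mathcal R(\cL^0,k_0):\mathfrak A^2_\sigma\to\mathfrak A^0_\sigma$ is an isomorphism.
\end{lem}

\begin{proof}
Let $\cL^0=A+B$. Since $A-B=i^{-1}\cL^0i$, we have $A+\vartheta B\ge c_1$ for $|\vartheta|\le1$. Suppose that $0\le\vartheta\le1$, $k\in\mathfrak A^2_0$, $\|k\|<1$ and $\mathcal R(A+\vartheta B,k)=0$.

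If $f$ is a unit eigenvector of $k$ with eigenvalue $\tau\ne0$, then $2\tau\ip{Af}f=\vartheta(1+\tau^2)\ip{Bf}f$. Since $\ip{Af}f\ge c_1+|\ip{Bf}f|$ and $|\tau|\le2|\tau|/(1+\tau^2)$, it follows that
\[
\|k\|\le\frac{\|B\|}{c_1+\|B\|}<1 .
\]
Next put $\tilde A=A-\vartheta kB$. Using the equation for $k$, we find
\[
\tilde A(1-k^2)=(1-k)(A+\vartheta B)(1-k)\ge c_1(1-\|k\|)^2 .
\]
So $\tilde A$ is strictly accretive for the equivalent inner product $\ip{(1-k^2)^{-1}\cdot}{\cdot}$, and $\|e^{-t\tilde A}\|$ decays exponentially, uniformly in $\vartheta$ and $k$. The operator $-\partial_k\mathcal R$ is $x\mapsto\tilde Ax+x\tilde A^T$, a bounded perturbation of $-\Delta_{\R^6}$. Its inverse $x\mapsto\int_0^\infty e^{-t\tilde A}xe^{-t\tilde A^T}dt$ is therefore uniformly bounded from $\mathfrak A^0_0$ to $\mathfrak A^2_0$. Also $\partial_\vartheta\mathcal R=B+kBk$ is uniformly bounded in $\mathfrak A_0^0$. Hence the implicit function theorem continues the solution $k=0$ at $\vartheta=0$, in steps of fixed length, to a solution $k_0$ at $\vartheta=1$.

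The equation for $k_0$ reads $Ak_0+k_0\tilde A^T=B$, so $k_0=\int_0^\infty e^{-tA}Be^{-t\tilde A^T}dt$. For small $\sigma_1>0$, the operator $e^{\sigma_1\langle y\rangle}Ae^{-\sigma_1\langle y\rangle}$ is accretive. Thus $e^{\sigma_1\langle y\rangle}k_0$ is Hilbert--Schmidt. By symmetry and Cauchy--Schwarz, $k_0\in\mathfrak A^0_{\sigma_1/2}$, and the equation then gives $k_0\in\mathfrak A^2_{\sigma_1/2}$. Invertibility in the weighted spaces follows by conjugation, as in Lemma \ref{border}.
\end{proof}

Fix $\sigma>0$ so small that Lemmas \ref{border} and \ref{ric0} hold for all positive weights up to $\sigma$, and that $Q_m\in H^4_{2\sigma}$ for $m$ near $m_j^0$.

\section{Approximate solutions and the adiabatic invariant}\label{sec3}

From now on $r$ is large and $\ee=e^{-c_0r}$. The constant $c_0>0$, and the radius $s$ below, will be decreased finitely many times, independently of $r$. For $p=(\alpha,\beta,m_1,m_2)\in\C^8$ and $0<s\le1/10$, set
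\begin{gather*}
|p|_r=\max(|\alpha|/r,|\beta|,|m_1|,|m_2|),\\
\Omega(s)=\big\{p:\ |\Re\alpha|>(\tfrac12-s)r,\ |\Im\alpha|<sr,\ |\beta|<s,\ |m_j-m_j^0|<s\big\}.
\end{gather*}
Let $\chi$ be a fixed radial cutoff rescaled by $r$, with $0\le\chi\le1$, $\chi=1$ for $|y|\le r/50$ and $\chi=0$ for $|y|\ge r/25$. The kernel
\[
G(y_1,y_2)=-\frac{\chi(y_1)\chi(y_2)}{4\pi|\alpha+y_2-y_1|}
\]
extends holomorphically to $\Omega(1/10)$, with $|z|$ continued as $\sqrt{z\cdot z}$. Its derivatives of order $n$ in $(\alpha,y_1,y_2)$ are $O(r^{-1-n})$. Given profiles $v_1(y_1)$ and $v_2(y_2)$, define
\begin{gather*}
W_j(y_j)=\int G\,|v_{j'}|^2dy_{j'},\qquad F=-\iint\nabla_\alpha G\,|v_1|^2|v_2|^2,\qquad b_j=(-1)^j\frac F{m_j},\\
U_j=W_j+\chi\,b_j\cdot y,\qquad \bar m=\frac{m_1m_2}{m_1+m_2},\qquad \D=2\beta\cdot\partial_\alpha+\frac F{\bar m}\cdot\partial_\beta .
\end{gather*}
If the $v_j$ are bounded in $H^4_\sigma$, then
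\begin{equation}\label{Wb}
|\nabla^nW_j|+|\nabla^nU_j|\lesssim r^{-1-n},\qquad |F|\lesssim r^{-2},\qquad m_jb_j=-\int|v_j|^2\nabla W_j+O(\ee).
\end{equation}
In particular, the vector field $\D$ has size $O(1/r)$ in the norm $|\cdot|_r$.

\begin{prop}\label{prof}
There are holomorphic $v_j(p)\in H^4_\sigma$ and $\omega_j(p)$ on some $\Omega(s)$ such that $(v_j,\omega_j)=(Q_{m_j},\omega_{m_j})+O(1/r)$,
\begin{gather}
\int|v_j|^2=m_j,\qquad \int y|v_j|^2=0,\qquad \ip{iv_j}{\nabla v_j}=0,\qquad\ip{v_j}{iQ_j}=0,\label{constr}\\
i\D v_j=\F(v_j)+(\omega_j+U_j)v_j+O_{H^2_\sigma}(\ee).\label{profeq}
\end{gather}
They take real $p$ to the real spaces and are equivariant under rotations.
\end{prop}

\begin{proof}
By Lemma \ref{border}, $\mathcal G_j$ has a holomorphic local inverse, which also extends $Q_m$ to complex $m$. Consider the system
\[
\mathcal G_j(v_j,\omega_j,\xi_j)=(if_j-U_jv_j,\ m_j,0,0,0),\qquad j=1,2,
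\]
where $p\in\Omega(2s)$ and $\|f_j\|_{H^4_\sigma}<\eta$, with $s$ and $\eta$ small. By \eqref{Wb} and the contraction principle, it has a locally unique solution. This solution is holomorphic in $(p,f)$ and equals $(Q_{m_j},\omega_{m_j},0)+O(\|f\|+1/r)$. Lemma \ref{iter} provides $f(p)=O(1/r)$ with $\D v_j=f_j+O(\ee)$. Each step of the construction respects reality and rotations.

We have obtained \eqref{constr}, and \eqref{profeq} with the extra term $\xi_j\cdot\psi_j$ on the right. Pair this equation with $iv_j$, $\nabla v_j$ and $iyv_j$. The left side gives zero, as one sees by applying $\D$ to \eqref{constr}. By \eqref{constr}, the only contribution of $\F(v_j)+(\omega_j+U_j)v_j$ is $-\frac12\int|v_j|^2\nabla U_j$, which is $O(\ee)$ by \eqref{Wb}. The matrix of pairings of $\psi_j$ with $(iv_j,\nabla v_j,iyv_j)$ is invertible at $v_j=Q_j$, hence nearby. So $\xi_j=O(\ee)$.
\end{proof}

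We next compute the leading corrections.

\begin{prop}\label{expand}
Let $T_j=v_j-Q_{m_j}$. For $p\in\Omega(s)$ with real masses,
\begin{equation}\label{T}
\|T_j\|_{H^4_\sigma}\lesssim r^{-3},\qquad \iint G|v_1|^2|v_2|^2=-\frac{m_1m_2}{4\pi|\alpha|}+O(r^{-6}).
\end{equation}
For real $p\in\Omega(s)$,
\begin{align}
\omega_j&=\omega_{m_j}+\frac{m_{j'}}{4\pi|\alpha|}+\D h_j+O(r^{-6}),\label{omega}\\
\D\beta&=-\mu\frac{\alpha}{|\alpha|^3}-\zeta\frac{\alpha}{|\alpha|^8}+O(r^{-8}).\label{force}
\end{align}
Here $h_j=O(r^{-3})$, $\D h_j=O(r^{-4})$, $\partial_ph_j=O(1)$, and $\zeta$ is a smooth, strictly positive function of $(m_1,m_2)$.
\end{prop}

\begin{proof}
Let $\tilde U_j=U_j-W_j(0)$ and $\tilde\omega_j=\omega_j+W_j(0)-\omega_{m_j}$. Taylor's formula, \eqref{Wb} and \eqref{constr} give $b_j+\nabla W_j(0)=O(r^{-4})$. Hence
\[
|\nabla^n\tilde U_j|\lesssim\min(r^{-1},r^{-3}\langle y\rangle^2),\qquad n\le2 .
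\]
Compare $\mathcal G_j(v_j,\omega_j+W_j(0),0)$ with $\mathcal G_j(Q_{m_j},\omega_{m_j},0)$. Since $\mathcal G_j^{-1}$ is Lipschitz, we get, in the norm of $H^4_\sigma$,
\[
\|T_j\|+|\tilde\omega_j|\lesssim\|\D T_j\|+r^{-3}+r^{-1}\|T_j\| .
\]
By Cauchy's estimate in $(\alpha,\beta)$, applying $\D$ gains a factor $1/r$ after decreasing $s$. Starting from $T_j=O(1/r)$ and repeating, we obtain $T_j,\tilde\omega_j=O(r^{-3})$ and $\D T_j=O(r^{-4})$. Consequently
\begin{equation}\label{lin}
\cL_{m_j}T_j+(\tilde\omega_j+\tilde U_j)Q_{m_j}=i\D T_j+O_{L^2}(r^{-6}).
\end{equation}

The density $\varrho_j=|v_j|^2-Q_{m_j}^2$ is $O(r^{-3})$ in weighted $L^1$, and its moments of order $0$ and $1$ vanish. By the mean value property, $\chi Q_{m_j}^2$ acts as a point mass $m_j+O(\ee)$. Let
\[
P_\alpha(y)=\frac{3(\alpha\cdot y)^2-|\alpha|^2|y|^2}{2|\alpha|^5}
\]
be the quadratic Taylor term of $|\alpha\pm y|^{-1}$. Expanding $G$ against the $\varrho_j$ gives the second part of \eqref{T}, and
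\begin{gather}
W_j(0)=-\frac{m_{j'}}{4\pi|\alpha|}+O(r^{-6}),\qquad \tilde U_j=-\frac{m_{j'}}{4\pi}P_\alpha+O(r^{-4}\langle y\rangle^3),\label{W0}\\
4\pi F=m_1m_2\nabla_\alpha\frac1{|\alpha|}+\sum_jm_{j'}\int\varrho_j\nabla_\alpha P_\alpha+O(r^{-8}).\label{F}
\end{gather}

Pair \eqref{lin} with $\Lambda Q_{m_j}$. By \eqref{ids} and the mass constraint, the first term gives $\omega_{m_j}\|T_j\|_{L^2}^2=O(r^{-6})$. The term with $\tilde U_j$ gives $O(\ee)$, because $\tilde U_j$ is harmonic on $|y|<r/50$ and vanishes at $0$. This proves \eqref{omega} with $h_j=2m_j^{-1}\ip{iT_j}{\Lambda Q_{m_j}}$.

The operator $L_+$ preserves the closed span of the functions $f(|y|)P(y)$, where $P$ is a harmonic quadratic form. It is positive definite there by Lemma \ref{known}. By rotation invariance and homogeneity,
\[
\ip{P_\alpha Q_{m_j}}{L_+^{-1}(P_\alpha Q_{m_j})}=\nu_j|\alpha|^{-6},\qquad \nu_j=\nu(m_j)>0,
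\]
and $\nu$ is smooth by scaling. Pair \eqref{lin} with $L_+^{-1}(Q_{m_j}\nabla_\alpha P_\alpha)$, which is $O(r^{-4})$ and orthogonal to $Q_{m_j}$. Using \eqref{W0}, we find
\[
\int\varrho_j\nabla_\alpha P_\alpha=2\ip{T_j}{Q_{m_j}\nabla_\alpha P_\alpha}+O(r^{-10})=\frac{m_{j'}\nu_j}{4\pi}\nabla_\alpha|\alpha|^{-6}+O(r^{-8}).
\]
With \eqref{F}, this gives \eqref{force} for $\zeta=3(m_2^2\nu_1+m_1^2\nu_2)/(8\pi^2\bar m)$.
\end{proof}

Our approximate solution is $R(q)=g_1v_1(p)+g_2v_2(p)$, where $p$ is determined by $q$. It is carried by the vector field
\[
X(q):\qquad \dot\alpha_j=2\beta_j,\quad\dot\beta_j=b_j,\quad\dot m_j=0,\quad\dot\theta_j=\omega_j+|\beta_j|^2,
\]
which acts on functions of $p$ as $\D$. For bounded $\beta_j$, the derivatives of $X$ are bounded, and $\partial_q^nR$ is bounded in $H^{4-n}$ for $n\le4$.

\begin{prop}\label{acc}
Let $\Psi=i\,dR\,X-\F(R)$. For real $q$ with $p\in\Omega(s)$ and $|\beta_j|\le1$, we have $\|\Psi\|_{L^2}+\|\partial_q\Psi\|_{L^2}\lesssim\ee$.
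\end{prop}

\begin{proof}
Along any path $q(t)$,
\begin{equation}\label{frame}
(i\partial_t+\Delta)g_jf=g_j\Big(i\partial_t+\Delta-i(\dot\alpha_j-2\beta_j)\cdot\nabla-\dot\theta_j+\beta_j\cdot\dot\alpha_j-|\beta_j|^2-\dot\beta_j\cdot y\Big)f .
\end{equation}
By \eqref{hardy} and the decay of the profiles,
\begin{equation}\label{pot}
\phi_{|R|^2}(\alpha_j+y)+b_j\cdot y=\phi_{|v_j|^2}(y)+U_j(y)+O(\ee)\qquad\text{for }|y|\le r/50 .
\end{equation}
Outside this ball, $\langle y\rangle v_j$ is $O(\ee)$ in $L^2$. So \eqref{profeq} gives $\Psi=O(\ee)$. Since $\partial_q^2\Psi$ is bounded in $L^2$, a difference quotient with step $\ee^{1/2}$ gives $\partial_q\Psi=O(\ee^{1/2})$. Now decrease $c_0$ and $s$.
\end{proof}

Apply to $R$ the sixteen vector fields $\partial_{\alpha_j}+\beta_j\partial_{\theta_j}$, $\partial_{\beta_j}$, $\partial_{m_j}$, $\partial_{\theta_j}$. The results have the form $\sum_jg_j\tau_{a,j}(p)$, where $\tau_a$ is holomorphic in $p$. By Proposition \ref{prof} and Cauchy's estimate, $\tau_a=\tau_a^0+O(s+1/r)$ in $L^2_{\sigma/2}$ on $\Omega(s)$ for small $s$. In particular, the matrix $\ip{i\partial_{q_a}R}{\partial_{q_b}R}$ has a uniformly bounded inverse. For $w=(w_1,w_2)$ define
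\begin{align*}
(\mathcal Bw)_j&=2v_j\Big(\phi_{\Re(\bar v_jw_j)}+\int G\,\Re(\bar v_{j'}w_{j'})\,dy_{j'}\Big),\\
(\cL(p)w)_j&=\big(-\Delta+\omega_j+\phi_{|v_j|^2}+U_j\big)w_j+(\mathcal Bw)_j+K\sum_a\ip w{i\tau_a}\,i\tau_{a,j}.
\end{align*}
This operator has the form \eqref{class} with weight $\sigma/2$. Its coefficients are holomorphic in $p$ and differ from those of $\cL^0$ by $O(s+1/r)$.

\begin{prop}\label{inv}
For real $p\in\Omega(s)$ there is a symmetric real-linear operator $S(p)$ on $L^2(\R^3;\C^2)$ such that $S\gtrsim1$, $\|\partial_pS\|\lesssim1$, $S-1$ is uniformly bounded from $L^2$ to $H^2_{\sigma/2}$, and
\begin{equation}\label{lyap}
\|\D S-Si\cL+\cL iS\|\lesssim\ee .
\end{equation}
\end{prop}

\begin{proof}
By Lemma \ref{ric0} and the implicit function theorem, the equation $i\mathcal R(\cL(p),k)=f$ has a holomorphic solution $k(p,f)$ near $k_0$ in $\mathfrak A^2_{\sigma/2}$, provided that $s$ and $f$ are small. Lemma \ref{iter} gives a bounded holomorphic $k(p)$ with
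\[
\D k=i\mathcal R(\cL,k)+O(\ee),\qquad\|k\|\le\tfrac12(1+\|k_0\|)<1 .
\]
For real $p$ set $S=(1+k)(1-k)^{-1}=1+2k(1-k)^{-1}$. All assertions but \eqref{lyap} follow at once. Let $M=(1-k)\cL(1-k)$. Since $(1+k)i=i(1-k)$ and $i(1+k)=(1-k)i$,
\[
(1-k)\big(\D S-Si\cL+\cL iS\big)(1-k)=2\D k-iM+Mi=2\big(\D k-i\mathcal R(\cL,k)\big).
\]
This proves \eqref{lyap}.
\end{proof}

We now fix $s$, put $s_*=s/10$, and let
\[
\mathcal P=\{q\in\R^{16}:\ |\alpha|\ge r/2,\ |\beta_j|\le s_*,\ |m_j-m_j^0|\le s_*\}.
\]
The results of this section hold on the $s_*$-neighborhood of $\mathcal P$.

\section{Stability of the approximate center dynamics}\label{sec4}

The field $X$ has two almost conserved quantities:
\begin{align*}
\tilde E&=|\beta|^2+\frac2{\bar m}\sum_j\big(\cH(v_j)-\cH(Q_{m_j})\big)+\frac1{\bar m}\iint G|v_1|^2|v_2|^2,\\
\tilde\ell&=\alpha\times\beta+\frac1{\bar m}\sum_j\ip{y\times\nabla v_j}{iv_j}.
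\end{align*}

\begin{lem}\label{cons}
The functions $\tilde E-E$ and $\tilde\ell-\ell$ are holomorphic and $O(1/r)$ on $\Omega(s)$. They are $O(r^{-6})$ when the masses are real. For real $p$, we have $|\D\tilde E|+|\D\tilde\ell|\lesssim\ee$.
\end{lem}

\begin{proof}
The bound $O(1/r)$ follows from Proposition \ref{prof}. The mass constraint gives $\cH(v_j)-\cH(Q_{m_j})=O(\|T_j\|_{H^1}^2)$. Also $\ip{y\times\nabla v_j}{iv_j}=\ip{y\times\nabla T_j}{iT_j}$. So \eqref{T} gives the bound $O(r^{-6})$.

Pairing \eqref{profeq} with $\D v_j$ and using \eqref{constr}, we get $2\D\cH(v_j)=-\int W_j\D|v_j|^2+O(\ee)$. Moreover,
\[
\D\iint G|v_1|^2|v_2|^2=-2\beta\cdot F+\sum_j\int W_j\D|v_j|^2,\qquad \bar m\,\D|\beta|^2=2\beta\cdot F .
\]
These add up to $\D\tilde E=O(\ee)$. Pairing \eqref{profeq} with $y\times\nabla v_j$, we get
\begin{align*}
\D\sum_j\ip{y\times\nabla v_j}{iv_j}&=-\sum_j\int|v_j|^2\,y\times\nabla W_j+O(\ee)\\
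&=-\iint(y_2-y_1)\times\nabla_\alpha G\,|v_1|^2|v_2|^2+O(\ee).
\end{align*}
Since $(\alpha+y_2-y_1)\times\nabla_\alpha G=0$, this equals $-\alpha\times F+O(\ee)$. It cancels $\bar m\,\D(\alpha\times\beta)=\alpha\times F$.
\end{proof}

Let $C_*$ be the constant produced in Section \ref{sec5}, which does not depend on the present section. Assume $\ee\le\kappa^3$. A \emph{$\kappa$-orbit from $q^1$} is a $C^1$ path $q:[0,t_*]\to\mathcal P$, with $t_*\le1/\kappa$, such that
\begin{equation}\label{korb}
|q(0)-q^1|\le C_*\kappa,\qquad|\dot q-X(q)|\le C_*\kappa^2 .
\end{equation}
Along a $\kappa$-orbit, $m_j$ and $m_1\beta_1+m_2\beta_2$ stay within $O(\kappa)$ of their values at $q^1$, because $X$ conserves them.

\begin{prop}\label{confine}
Let $q^0$ be as in Theorem \ref{thm1}, and let $\kappa\le cr^{-1/2}$ with $c$ small. Then a $\kappa$-orbit from $q^0(0)$ satisfies \eqref{orb1} and \eqref{orb2}, and it does not meet $\partial\mathcal P$.
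\end{prop}

\begin{proof}
By Lemma \ref{cons}, $|\partial_p\tilde E|\lesssim|\beta|+1/r$ and $|\partial_p\tilde\ell|\lesssim|\alpha|$. Integrating the derivatives of $\tilde E$ and $\tilde\ell$ along the path gives the bound on $\ell$, and
\[
|E-E^0|\lesssim r^{-6}+\kappa\big(r^{-1/2}+\max|\beta|\big).
\]
Since $|\beta|^2=E+\mu/|\alpha|$ and $E^0<0$, we deduce that $|\beta|\lesssim r^{-1/2}$. This proves \eqref{orb2}. It also shows that $|\beta_j|\lesssim r^{-1/2}$ and $\kappa\max|\alpha|\lesssim\kappa r+r^{-1/2}$.

It remains to exclude $|\alpha|=\rho:=r/2$. At such a time, $\Pi:=|\ell|^2-\mu\rho-E\rho^2\le0$. Let $r_p\in[r,C_er]$ be the pericenter distance of $q^0$. Then $|\ell^0|^2=E^0r_p^2+\mu^0r_p$ and $E^0\ge-\mu^0/(2r_p)$. Therefore
\[
\Pi^0=(r_p-\rho)\big(\mu^0+E^0(r_p+\rho)\big)\ge\mu^0r/8 .
\]
But the bounds above give $|\Pi-\Pi^0|\lesssim1+\kappa r^{3/2}$, which is a contradiction for small $c$.
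\end{proof}

\begin{prop}\label{track}
Let $q^0$ be as in Theorem \ref{thm2}.
\begin{enumerate}
\item If $r^{-11/2}\le\kappa\le r^{-2}$, a $\kappa$-orbit from $q^0(0)$ satisfies $|q(t)-q^0(t)|\lesssim r^{-1/2}+\kappa t$.
\item Let the eccentricity be at least $e_0$, and let $\kappa=r^{-6}$ and $|q^1-q^0(0)|\le1/r$. If a $\kappa$-orbit from $q^1$ satisfies $|\alpha-\alpha^0|\le1$ on $[0,t_*]$, then $t_*\lesssim r^{11/2}/e_0$ for large $r$.
\item If $q^0$ is circular, there is $q^1=q^0(0)+O(r^{-3})$ such that, for $\kappa=e^{-cr}$, a $\kappa$-orbit from $q^1$ satisfies $|q(t)-q^0(t)|\lesssim r^{-3}$ for $t\le\kappa^{-1/4}$.
\end{enumerate}
\end{prop}

\begin{proof}
We use the variables $Z=(\ba,\bb)=(\alpha/r,r^{1/2}\beta)$ and $\tau=r^{-3/2}t$, with $'=d/d\tau$. The Kepler field is $V(Z)=(2\bb,-\mu^0\ba/|\ba|^3)$.

(1) By Proposition \ref{confine}, $Z$ stays in a fixed compact set made of nondegenerate ellipses of $V$, and its Kepler energy differs from that of $Z^0$ by $O(\kappa r^{1/2})$. By \eqref{force} and \eqref{korb},
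\[
Z'-V(Z)=O(r^{-5}+\kappa)=O(\kappa r^{1/2}).
\]
Let $n(Z)$ be the mean motion, which is a smooth function of the energy alone. The flow $\Phi_\varphi$ of $V/n$ is $2\pi$-periodic, so its derivative is bounded on our compact set uniformly in $\varphi$. With $\varphi(\tau)=\int_0^\tau n(Z)$, we have
\[
\big(\Phi_{-\varphi}(Z)\big)'=D\Phi_{-\varphi}(Z)\big(Z'-V(Z)\big),\qquad \varphi=n(Z^0)\tau+O(\kappa r^{1/2}\tau).
\]
Hence $|Z-Z^0|\lesssim\kappa r^{1/2}(1+\tau)$. Also $\sum m_j^0\beta_j=O(\kappa)$ and $\sum m_j^0\alpha_j=O(\kappa(1+t))$. So $\alpha_j$ and $\beta_j$ differ from $\alpha_j^0$ and $\beta_j^0$ by $O(\kappa(r^{3/2}+t))$.

For the phases, \eqref{omega} gives
\[
\frac d{dt}(\theta_j-h_j)=\omega_{m_j^0}+\Big(\frac{m_{j'}^0}{m_1^0+m_2^0}\Big)^2|\beta|^2+\frac{m_{j'}^0}{4\pi|\alpha|}+O(\kappa).
\]
Moreover,
\[
|\beta|^2-\frac{\mu^0}{|\alpha|}=E^0+O(\kappa),\qquad 2|\beta|^2-\frac{\mu^0}{|\alpha|}=\frac d{dt}(\alpha\cdot\beta)+O(\kappa).
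\]
The same three relations hold for $q^0$, without $h_j$ and without errors. Eliminating $|\beta|^2$ and $1/|\alpha|$ and integrating, we get
\[
|\theta_j-\theta_j^0|\lesssim r^{-3}+\kappa(1+t)+|\alpha\cdot\beta-\alpha^0\cdot\beta^0|\lesssim r^{-3}+\kappa(r+t).
\]
Since $\kappa\le r^{-2}$, this proves (1).

(2) We may assume that $t_*\ge r^{3/2}$. Let $\mu^1=\mu^0+O(1/r)$ be the value of $\mu$ at $q^1$, and let $\zeta^0=\zeta(m_1^0,m_2^0)$. By \eqref{force},
\[
\ba'=2\bb+O(r^{-6}),\qquad\bb'=-\mu^1\frac{\ba}{|\ba|^3}-r^{-5}\zeta^0\frac{\ba}{|\ba|^8}+O(r^{-6}).
\]
By hypothesis $\ba-\ba^0=O(1/r)$, so $(\bb-\bb^0)'=O(1/r)$. Integrating the first equation over intervals of unit length gives $\bb-\bb^0=O(1/r)$. Thus the Runge--Lenz vector $\mathbf A=2\bb\times(\ba\times\bb)-\mu^1\ba/|\ba|$ changes by $O(1/r)$ over any whole number of periods of $Z^0$. On the other hand, with $\mathbf L=\ba^0\times\bb^0$,
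\[
\mathbf A'=-2r^{-5}\zeta^0|\ba^0|^{-8}\,\ba^0\times\mathbf L+O(r^{-6}).
\]
Let $e_*\ge e_0$ be the eccentricity and $\varphi$ the angle from the pericenter. Then $|\ba^0|^{-1}=\mu^0(1+e_*\cos\varphi)/(2|\mathbf L|^2)$ and $d\tau=|\ba^0|^2d\varphi/(2|\mathbf L|)$. So the integral of $|\ba^0|^{-8}\ba^0$ over a period is orthogonal to $\mathbf L$, and its length is comparable to
\[
\int_0^{2\pi}(1+e_*\cos\varphi)^5\cos\varphi\,d\varphi\ge5\pi e_0 .
\]
If $[0,t_*]$ contains $N$ periods, we conclude for large $r$ that $Ne_0r^{-5}\lesssim1/r$. This gives (2).

(3) Write $\ba^0\times\bb^0=L^0\mathbf n$ with $L^0>0$ and $|\mathbf n|=1$. Let $\varpi=(L,m_1,m_2)$ be near $\varpi^0=(L^0,m_1^0,m_2^0)$. On the manifold $\{\ba\times\bb=L\mathbf n\}$, the scaled Kepler energy is $b_{\rm rad}^2+L^2/|\ba|^2-\mu/|\ba|$, where $b_{\rm rad}$ is the radial part of $\bb$. It has a transversally nondegenerate minimum on the circular orbit.

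By Lemma \ref{cons} and Cauchy's estimate, $r\tilde E$ and $r^{-1/2}\tilde\ell$ differ from their Kepler counterparts by $O(r^{-5})$ in $C^3$ as functions of $Z$. They are also Lipschitz in the masses and equivariant under rotations. By the implicit function theorem, $\tilde E$ has a transversally nondegenerate circle of local minima $\mathcal C_\varpi$ on $\{r^{-1/2}\tilde\ell=L\mathbf n\}$. This circle is an orbit of the rotations about $\mathbf n$, depends continuously on $\varpi$, and lies within $O(r^{-5})$ of the Kepler circle. For $Z$ near it and masses $\hat m$ near $m$,
\begin{equation}\label{lyapcirc}
\operatorname{dist}(Z,\mathcal C_\varpi)^2\lesssim r\big|\tilde E(Z,\hat m)-\tilde E(\mathcal C_\varpi,m)\big|+\big|r^{-1/2}\tilde\ell(Z,\hat m)-L\mathbf n\big|+|\hat m-m| .
\end{equation}

Let $\varphi$ be the polar angle of $\alpha$ about $\mathbf n$. The three rates
\[
r^{3/2}\D\varphi,\qquad \omega_j+\Big(\frac{m_{j'}}{m_1+m_2}\Big)^2|\beta|^2\quad(j=1,2)
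\]
are constant on $\mathcal C_\varpi$. By \eqref{omega}, they differ by $O(r^{-4})$ from their Kepler values. As functions of $\varpi$, those values are $\mu^2/(2L^3)$ and $\omega_{m_j}+O_{C^1}(1/r)$, so they define a local diffeomorphism, uniformly in $r$. Brouwer's theorem therefore gives $\varpi=\varpi^0+O(r^{-4})$ for which the three rates equal those of $q^0$.

Choose $q^1$ on $\mathcal C_\varpi$, with the polar angle and the phases of $q^0(0)$, and with zero center of mass and total momentum. Then $q^1=q^0(0)+O(r^{-3})$. Along a $\kappa$-orbit from $q^1$, Lemma \ref{cons} bounds the right side of \eqref{lyapcirc} by $O(r\kappa)$. By continuity, $Z$ stays within $O((r\kappa)^{1/2})$ of $\mathcal C_\varpi$. So $\varphi$, the $\theta_j$ and the center of mass differ from those of $q^0$ by $O(r^2\kappa^{1/2}(1+t))$. This is exponentially small for $t\le\kappa^{-1/4}$, and (3) follows.
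\end{proof}

\section{Modulation and error estimates}\label{sec5}

The theorems reduce to the following statement.

\begin{prop}\label{main}
There are $c,C_*>0$ such that the following holds for large $r$. Let $q^1\in\mathcal P$ be at distance at least $s_*/2$ from $\partial\mathcal P$. Suppose that $\ee^{1/3}\le\kappa\le c$ and $\|u_0-R(q^1)\|_{H^1}\le\kappa$. Then there is a $\kappa$-orbit $q$ from $q^1$ on $[0,t_*]$, where $t_*=c/\kappa$ or $q(t_*)\in\partial\mathcal P$, such that
\[
\|u(t)-R(q(t))\|_{L^2}\lesssim\kappa,\qquad\|u(t)-R(q(t))\|_{H^1}\lesssim\kappa^{1/2}.
\]
\end{prop}

\begin{proof}[Proof of Theorems \ref{thm1} and \ref{thm2} assuming Proposition \ref{main}]
Take $c\le c_0/3$ small and $R_0=R(q^0(0))$. By \eqref{T}, $\|R(q)-\Sigma(q)\|_{H^1}\lesssim r^{-3}$ on $\mathcal P$, which gives \eqref{R0}. Proposition \ref{confine} shows that $t_*=c/\kappa$, and Theorem \ref{thm1} follows.

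The map $\Sigma$ is Lipschitz into $H^1$. Hence Proposition \ref{track}(1) gives Theorem \ref{thm2}(1), and Proposition \ref{track}(3) gives Theorem \ref{thm2}(3) with $R_0'=R(q^1)$. In the second case the bound on $q-q^0$ itself keeps $q$ away from $\partial\mathcal P$.

For Theorem \ref{thm2}(2), let $\kappa=r^{-6}$ and $\|u_0-R(q^1)\|_{H^1}\le\kappa$, where $|q^1-q^0(0)|\le1/r$. Suppose that $d(t)<\delta_0$ on $[0,C'r^{11/2}]$. The first derivatives of $\Sigma$ are uniformly independent in $L^2$, and the second ones are bounded. Thus $|q-q^0|\lesssim\|\Sigma(q)-\Sigma(q^0)\|_{L^2}$ as long as $|q-q^0|$ is below a fixed constant. If $\delta_0$ is small, continuity gives $|q-q^0|\lesssim\delta_0$, so $q$ stays away from $\partial\mathcal P$ and $|\alpha-\alpha^0|\le1$. Since $C'r^{11/2}<c/\kappa$ for large $r$, this holds on the whole interval. For large $C'$ it contradicts Proposition \ref{track}(2).
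\end{proof}

\begin{proof}[Proof of Proposition \ref{main}]
By the conservation laws, $\|u(t)\|_{H^1}\lesssim1$ for all $t$. Since $u\in C(\R;H^1)\cap C^1(\R;H^{-1})$, the computations below are justified by the duality between these spaces. We write $\|\cdot\|_2$ for the $L^2$ norm.

\medskip\noindent\textbf{Step 1:} Decomposition of the solution.

Write $\partial_a=\partial_{q_a}$. The matrix $\ip{i\partial_aR}{\partial_bR}$ is uniformly invertible. By the implicit function theorem, there is a $C^1$ path $q(t)$ such that $\eps=u-R(q)$ satisfies
\begin{equation}\label{orth}
\ip{i\eps}{\partial_aR}=0\quad(1\le a\le16),\qquad |q(0)-q^1|+\|\eps(0)\|_{H^1}\lesssim\kappa .
\end{equation}
It exists as long as $q\in\mathcal P$ and $\|\eps\|_2$ is below a fixed constant, and we work on such an interval. Note that $\|\eps\|_{H^1}\lesssim1$. With $\Mod=\dot q-X(q)$,
\begin{equation}\label{epseq}
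i\dot\eps=\F'(R)\eps+\mathcal N-\Psi-i\,dR\,\Mod,
\end{equation}
where
\[
\F'(R)\eps=-\Delta\eps+\phi_{|R|^2}\eps+2\phi_{\Re(\bar R\eps)}R,\qquad\mathcal N=2\phi_{\Re(\bar R\eps)}\eps+\phi_{|\eps|^2}u .
\]
By \eqref{hardy}, $\|\mathcal N\|_2\lesssim\|\eps\|_2^2$.

\medskip\noindent\textbf{Step 2:} The modulation error is quadratic.

Differentiating the definition of $\Psi$ gives
\[
\F'(R)\partial_aR=i\,d(\partial_aR)X+i\,dR\,\partial_aX-\partial_a\Psi .
\]
The operator $\F'(R)$ is symmetric. So \eqref{orth} implies
\[
\ip{\F'(R)\eps}{\partial_aR}+\ip{i\eps}{d(\partial_aR)X}=-\ip\eps{\partial_a\Psi}.
\]
Differentiating \eqref{orth} in time now yields
\[
\ip{i\,dR\,\Mod}{\partial_aR}-\ip{i\eps}{d(\partial_aR)\Mod}=\ip{\mathcal N-\Psi}{\partial_aR}-\ip\eps{\partial_a\Psi}.
\]
By Proposition \ref{acc},
\begin{equation}\label{mod}
|\Mod|\lesssim\|\eps\|_2^2+\ee .
\end{equation}

\medskip\noindent\textbf{Step 3:} The equation near the solitons.

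Let $\tilde\chi(y)=\chi(2y)$, $w_j=\tilde\chi\,g_j^{-1}\eps$ and $w=(w_1,w_2)$. The two cutoffs, centered at $\alpha_1$ and $\alpha_2$, have disjoint supports, so $\|w\|_2\le\|\eps\|_2$. By \eqref{orth} and the decay of $\tau_a$, we have $\ip w{i\tau_a}=O(\ee)$. Thus the finite-rank part of $\cL(p)w$ is $O(\ee)$ in $L^2$.

Next, $\bar R\eps=\sum_j(\bar v_j\,g_j^{-1}\eps)(\cdot-\alpha_j)$, and no relative phase appears in this expression. Since $\|(1-\tilde\chi)v_j\|_{H^1}\lesssim\ee$, \eqref{hardy} gives
\begin{equation}\label{exch}
2\phi_{\Re(\bar R\eps)}R=\sum_jg_j(\mathcal Bw)_j+O_{L^2}(\ee),\qquad\|(1-\tilde\chi)\mathcal Bw\|_2\lesssim\ee .
\end{equation}
Now apply $\tilde\chi g_j^{-1}$ to \eqref{epseq}, and use \eqref{frame}, \eqref{pot} and \eqref{exch}. We obtain
\begin{equation}\label{weq}
i\dot w=\cL(p)w+f,\qquad\|f\|_{L^2_{-\sigma/2}}\lesssim\|\eps\|_2^2+\ee .
\end{equation}
Indeed, $f_j$ consists of three kinds of terms.
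\begin{itemize}
\item Terms of size $O(\|\eps\|_2^2+\ee)$ in $L^2$. They come from $\mathcal N$, $\Psi$, $dR\,\Mod$ and the errors just listed.
\item Terms bounded by $|\Mod|\big(|\nabla g_j^{-1}\eps|+\langle y\rangle|g_j^{-1}\eps|\big)$. They come from \eqref{frame} and are controlled by \eqref{mod}.
\item The commutator $[\Delta,\tilde\chi]g_j^{-1}\eps$. It is bounded in $L^2$ and supported in $|y|\ge r/100$, so it is $O(\ee)$ in $L^2_{-\sigma/2}$.
\end{itemize}

\medskip\noindent\textbf{Step 4:} The $L^2$ bound.

Define
\[
\mathcal I=\|\eps\|_2^2+\ip{(S(p)-1)w}w=\big(\|\eps\|_2^2-\|w\|_2^2\big)+\ip{Sw}w .
\]
By Proposition \ref{inv}, $\mathcal I\sim\|\eps\|_2^2$. From \eqref{epseq}, \eqref{mod} and \eqref{exch},
\[
\frac d{dt}\|\eps\|_2^2=2\ip w{-i\mathcal Bw}+O(\|\eps\|_2^3+\ee)=2\ip w{-i\cL w}+O(\|\eps\|_2^3+\ee).
\]
From \eqref{weq}, and since $\dot S=\D S+O(|\Mod|)$,
\begin{align*}
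\frac d{dt}\ip{(S-1)w}w={}&\ip{(\D S-Si\cL+\cL iS)w}w-2\ip w{-i\cL w}\\
&+2\ip{(S-1)w}{-if}+O(|\Mod|\,\|w\|_2^2).
\end{align*}
When we add these identities, the terms $2\ip w{-i\cL w}$ cancel. The first term on the right is $O(\ee)$ by \eqref{lyap}. The term with $f$ is $O(\|\eps\|_2^3+\ee)$, because $S-1$ maps $L^2$ into $L^2_{\sigma/2}$. Therefore
\[
|\dot{\mathcal I}|\lesssim\|\eps\|_2^3+\ee\lesssim\mathcal I^{3/2}+\kappa^3,\qquad\mathcal I(0)\lesssim\kappa^2 .
\]
If $c$ is small, a continuity argument gives $\|\eps\|_2\lesssim\kappa$ for $t\le c/\kappa$, as long as $q\in\mathcal P$. With \eqref{orth} and \eqref{mod}, this proves \eqref{korb} for a constant $C_*$ that is unaffected by decreasing $c$.

\medskip\noindent\textbf{Step 5:} The $H^1$ bound.

Since $\F(R)=i\,dR\,X-\Psi$,
\[
\frac d{dt}\cH(R)=\ip{\F(R)}{dR\,(X+\Mod)}=O(\ee+|\Mod|)=O(\kappa^2).
\]
Energy conservation for $u$ then gives $\cH(u)-\cH(R)=O(\kappa)$ on $[0,t_*]$. On the other hand, \eqref{hardy} and the $H^2$ bound on $R$ give
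\[
\cH(R+\eps)-\cH(R)=\tfrac12\|\nabla\eps\|_2^2+O(\|\eps\|_2).
\]
Hence $\|\nabla\eps\|_2^2\lesssim\kappa$, which finishes the proof.
\end{proof}

\appendix

\section{The iteration lemma}

The following lemma was used in Propositions \ref{prof} and \ref{inv}. In both cases $\mathcal Y$ is the vector field $\D$. In the first, only the $v$-components of $f$ enter $\mathcal Z$; in the second, $\mathcal Y$ does not depend on $f$.

\begin{lem}\label{iter}
Let $\mathcal X$ be a complex Banach space. Let $\mathcal Z$ and $\mathcal Y$ be holomorphic on $\Omega(2s)\times\{f\in\mathcal X:\|f\|<\eta\}$, with values in $\mathcal X$ and $\C^8$ respectively, and suppose that $\|\mathcal Z\|\le C_1$ and $|\mathcal Y|_r\le C_1/r$. Then for large $r$ there is a holomorphic $f:\Omega(s)\to\mathcal X$ such that $z(p)=\mathcal Z(p,f(p))$ satisfies
\[
\|f(p)\|\lesssim1/r,\qquad\|dz(p)\,\mathcal Y(p,f(p))-f(p)\|\lesssim e^{-c_0r}.
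\]
All constants depend only on $s$, $\eta$ and $C_1$.
\end{lem}

\begin{proof}
Let $\|\cdot\|_a$ be the supremum norm on $\Omega(a)$. For a holomorphic $f$, put $z_f=\mathcal Z(\cdot,f)$, $\mathcal Y_f=\mathcal Y(\cdot,f)$ and $\mathcal Tf=dz_f\,\mathcal Y_f$. Suppose that $\|f\|_a,\|g\|_a\le\eta/2$. Cauchy's estimate in $\mathcal X$ gives
\[
\|z_f-z_g\|_a+r\sup_{\Omega(a)}|\mathcal Y_f-\mathcal Y_g|_r\lesssim\|f-g\|_a .
\]
Every $|\cdot|_r$-ball of radius $h$ centered in $\Omega(a-h)$ lies in $\Omega(a)$. Writing
\[
\mathcal Tf-\mathcal Tg=d(z_f-z_g)\,\mathcal Y_f+dz_g\,(\mathcal Y_f-\mathcal Y_g)
\]
and using Cauchy's estimate in $p$, we get
\[
\|\mathcal Tf-\mathcal Tg\|_{a-h}\le\frac{C_2}{rh}\|f-g\|_a .
\]
Similarly, $\|\mathcal T0\|_{3s/2}\le C_3/r$. Take $h=2C_2/r$, $a_n=3s/2-nh$, $f_0=0$ and $f_{n+1}=\mathcal Tf_n$. By induction, as long as $a_n\ge s$,
\[
\|f_{n+1}-f_n\|_{a_n}\le2^{-n}C_3/r,\qquad\|f_{n+1}\|_{a_n}\le2C_3/r\le\eta/2 .
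\]
The function $f=f_n$ with $n=\lfloor sr/(4C_2)\rfloor$ has the required properties.
\end{proof}

\begin{thebibliography}{99}

\bibitem{BM} D. Bambusi and A. Maspero, \emph{Freezing of energy of a soliton in an external potential}, Comm. Math. Phys. 344 (2016); arXiv:1503.08608.

\bibitem{BH} J. W. Burby and E. Hirvijoki, \emph{Normal stability of slow manifolds in nearly-periodic Hamiltonian systems}, arXiv:2104.02190.

\bibitem{Caz} T. Cazenave, \emph{Semilinear Schr\"odinger equations}, Courant Lecture Notes 10, AMS, 2003.

\bibitem{CL} T. Cazenave and P.-L. Lions, \emph{Orbital stability of standing waves for some nonlinear Schr\"odinger equations}, Comm. Math. Phys. 85 (1982).

\bibitem{GMM} M. Grillakis, M. Machedon and D. Margetis, \emph{Second-order corrections to mean field evolution of weakly interacting bosons. I}, Comm. Math. Phys. 294 (2010).

\bibitem{GMS} M. Grillakis, D. Margetis and S. Sorokanich, \emph{Many-body excitations in trapped Bose gas: a non-Hermitian view}, arXiv:2106.02152.

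\bibitem{KMR} J. Krieger, Y. Martel and P. Rapha\"el, \emph{Two-soliton solutions to the three-dimensional gravitational Hartree equation}, Comm. Pure Appl. Math. 62 (2009); arXiv:0811.3637.

\bibitem{KW} K. U. Kristiansen and C. Wulff, \emph{Exponential estimates of symplectic slow manifolds}, arXiv:1208.4219.

\bibitem{Len} E. Lenzmann, \emph{Uniqueness of ground states for pseudorelativistic Hartree equations}, Anal. PDE 2 (2009).

\bibitem{Lieb} E. H. Lieb, \emph{Existence and uniqueness of the minimizing solution of Choquard's nonlinear equation}, Stud. Appl. Math. 57 (1977).

\bibitem{Mac} R. S. MacKay, \emph{Slow manifolds}, in Energy Localisation and Transfer, World Scientific, 2004.

\bibitem{Nei} A. I. Neishtadt, \emph{The separation of motions in systems with rapidly rotating phase}, J. Appl. Math. Mech. 48 (1984).

\bibitem{Sterne} T. E. Sterne, \emph{Apsidal motion in binary stars}, Mon. Not. R. Astron. Soc. 99 (1939).

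\bibitem{Wu1} Y. Wu, \emph{Existence of multisoliton solutions of the gravitational Hartree equation in three dimensions}, arXiv:2407.18686.

\bibitem{Wu2} Y. Wu, \emph{Finite-time stability of two-soliton solutions of the Hartree equation with elliptic trajectories}, arXiv:2607.01806.

\end{thebibliography}

\end{document}
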